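# The remainder in Weyl's law for sub-Laplacians and Rockland operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a sub-Laplacian, or any nonnegative Rockland differential operator of order $m$, on a closed equiregular sub-Riemannian manifold of step $s$ and Hausdorff dimension $Q$. We prove that the number of eigenvalues below $\lambda^m$ is $C\lambda^Q+O(\lambda^{Q-1/s})$. We obtain Hörmander's remainder $O(\lambda^{Q-1})$ whenever the distribution is locally that of a Carnot group, and $O(\lambda^{Q-1+\epsilon})$ for every smooth distribution of step two. The exponent $Q-1$ is optimal for this class of operators.

## 1. Introduction

Complex powers give the leading term in Weyl's law. This was Guillemin's purpose in [G], and it is the first application named by Ammann, Lauter, Nistor and Vasy [ALNV]. The poles of the zeta function do not, however, give a remainder. For elliptic operators the remainder is Hörmander's theorem [H1], proved with a parametrix for the wave group. No such parametrix is known for general sub-Laplacians. We obtain remainders from commutator estimates instead.

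### Setting

Let $M$ be a closed manifold of dimension $n\ge2$ with a smooth positive density. Let $\mathcal D\subset TM$ be an equiregular distribution of step $s$. This means that the brackets of length at most $k$ span subbundles $\mathcal D^k$, and $\mathcal D^s=TM$. Put $Q=\sum_k k\,\operatorname{rank}(\mathcal D^k/\mathcal D^{k-1})$.

Let $X_1,X_2,\dots$ be finitely many vector fields spanning $\mathcal D$. They act on a Hermitian bundle $\mathcal E$ through a connection. Let $W^k$ be the space of sections $u$ with $X^Iu\in L^2$ for all words of length $|I|\le k$. We consider a nonnegative, essentially self-adjoint operator with smooth coefficients,
$$P=\sum_{|I|\le m}P_IX^I,\qquad \operatorname{Dom}P^k=W^{mk}\quad(k=1,2,\dots).\tag{1}$$
The domain condition is maximal hypoellipticity. It holds for sub-Laplacians [RS] and for all formally self-adjoint Rockland differential operators [DH1], [DH2, Lemma 1]. Examples are the Rumin Laplacians and the Kohn Laplacian under condition $Y(q)$.

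Let $\varphi_j$ be an orthonormal eigenbasis, with $P\varphi_j=\lambda_j^m\varphi_j$. Set
$$e(y,\lambda)=\sum_{\lambda_j\le\lambda}|\varphi_j(y)|^2,\qquad N(\lambda)=\int_Me(y,\lambda)\,dy .$$

### Previous results

Métivier [Mét] proved $N(\lambda)\sim C\lambda^Q$ for sums of squares; see also Menikoff–Sjöstrand [MS]. Ponge [P] constructed complex powers and obtained the leading term on Heisenberg manifolds, and Dave–Haller [DH2] did so in the full setting above. Colin de Verdière–Hillairet–Trélat [CHT] obtain leading terms for singular structures, and Liu–McDonald–Sukochev–Zanin [LMSZ] for operators on graded groups.

Precise remainders were known in special geometries:

- Melrose [Mel] treated three-dimensional contact manifolds.
- Ivrii [I, §3.2.5] gives precise remainders for operators with a symplectic characteristic manifold. In our setting this requires step two and a nondegenerate Levi form.
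- Strichartz [St] treated Heisenberg nilmanifolds, whose spectrum is explicit.
- Savale [Sa] proved $O(\lambda^{Q-1})$ for sub-Laplacians on four-dimensional quasi-contact manifolds, where abnormal curves are present. His proof uses a normal form specific to that dimension.

To my knowledge no power saving was known for general equiregular structures, even for scalar sub-Laplacians.

### Results

Call $\mathcal D$ *flat* if it is locally diffeomorphic to the horizontal distribution of a Carnot group. This puts no restriction on the metric or on the coefficients of $P$. Contact, even-contact and Engel distributions are flat, and so is every equiregular distribution in dimension at most four.

**Theorem.** *Let $P$ satisfy (1). There is a bounded function $c$ on $M$ such that the following hold as $\lambda\to\infty$.*

**(a)** *For every $\mathcal D$, uniformly in $y$,*
$$e(y,\lambda)=c(y)\lambda^Q+O(\lambda^{Q-1/s}).$$

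**(b)** *If $\mathcal D$ is flat, of any step, then uniformly in $y$,*
$$e(y,\lambda)=c(y)\lambda^Q+O(\lambda^{Q-1}).$$

**(c)** *If $s=2$, then for every $\epsilon>0$,*
$$\int_M|e(y,\lambda)-c(y)\lambda^Q|\,dy=O(\lambda^{Q-1+\epsilon}).$$

*In each case $N(\lambda)-\lambda^Q\int_Mc$ satisfies the same bound.*

**(d)** *For every $s$ and every $\gamma>0$, there is a flat example of step $s$ in which $N(\lambda)-\lambda^Q\int_M c$ is not $O(\lambda^{Q-1-\gamma})$.*

Taking the Laplace transform of (a) identifies $\Gamma(1+Q/m)c(y)$ with the trace of the leading heat coefficient, which is positive [DH2, Theorem 1]. Part (c) allows the rank of the Levi form to vary arbitrarily.

Put $\theta=1/s$ in case (a) and $\theta=1$ in case (b). Subtracting two values of $e$ gives the spectral cluster bound
$$\|1_{[\lambda,\lambda+\lambda^{1-\theta}]}(P^{1/m})\|_{L^2\to L^\infty}\le C\lambda^{(Q-\theta)/2}.$$

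I do not know whether the exponent $Q-1$ holds for non-flat distributions of step $s\ge3$. The examples in (d) have large order $m$. Better remainders are possible for particular operators, as in the symplectic case.

### Method

We show that a wave issued from a point does not soon return. An approximate generator of dilations has positive commutator with $P$, as in Mourre's theory [Mo] and Ivrii's microhyperbolicity [I]. The Euler vector field suffices for (a) and (b).

For (c) we construct a generator that depends on the vertical frequency. It works for a time proportional to the distance to an algebraic hypersurface containing the degenerations of the Levi form. The reciprocal of this distance is almost integrable, and this gives the exponent $Q-1+\epsilon$.

## 2. Uniform estimates

### 2.1. Tame families

Let $h>0$ be small and $H=h^mP$. For $k\in\mathbb Z$ let $\mathcal H^k$ have norm $\|(1+H)^ku\|$. For $k\ge0$ this norm is uniformly equivalent to $\sum_{|I|\le mk}\|(hX)^Iu\|$. This follows from (1) and the inequality $\|u\|_{W^j}^2\le C\|u\|_{W^{j-1}}\|u\|_{W^{j+1}}$, which comes from integration by parts.

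Operators and vectors below depend on $h$ and on auxiliary parameters such as $y$. All bounds are uniform in these. An operator $B$ is:

- *tame* if, for some $N$, it is bounded $\mathcal H^{k+N}\to\mathcal H^k$ for all $k$;
- *smoothing* if it is bounded $\mathcal H^{-k}\to\mathcal H^k$ for all $k$;
- *tempered* if $h^NB$ is tame for some $N$;
- *negligible* if $h^{-N}B$ is tame for every $N$.

A vector $v$ is *tame* if it is bounded in some $\mathcal H^{-N}$. It is *negligible* if every $h^{-N}v$ is tame.

Tame operators form a $*$-algebra. It contains the $hX_i$ and every function $b$ with all $(hX)^Ib$ bounded; for negative $k$ use adjoints. Interpolation gives a fact that we use often.

**(I)** If $B$ is negligible and some $h^NB$ is smoothing, then $B=O(h^\infty)$ between any two spaces $\mathcal H^k$. Likewise, a negligible vector that is bounded in every $\mathcal H^k$ is $O(h^\infty)$ in every $\mathcal H^k$.

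### 2.2. Exponential coordinates

Choose a local frame $Y_1,\dots,Y_n$ with weights $\nu_j$ such that $\{Y_j:\nu_j\le k\}$ spans $\mathcal D^k$. After a cutoff, $h^{\nu_j}Y_j$ is tame. We trivialize $\mathcal E$ unitarily and let vector fields act componentwise. This changes only lower-order coefficients in (1). Finitely many such frames cover $M$.

Near $y$ use the coordinates $x\mapsto\exp(\sum x_jY_j)y$. Put
$$d_rx=(r^{\nu_j}x_j)_j,\qquad U_r=d_r\{|x|<1\},\qquad E=\sum\nu_jx_j\partial_{x_j},$$
with $E$ cut off outside a fixed neighbourhood of $y$.

These coordinates are privileged [Mét], [J]. That is, the fields $r^{\nu_j}d_r^*Y_j$ extend smoothly to $r=0$, jointly in $(y,r,x)$, and remain a frame there. We use three consequences.

**(E1)** For a unit vector $\mathbf e\in\mathcal E_y$, the vector $h^{Q/2}\delta_y\mathbf e$ is tame. This is the Euclidean Sobolev inequality after rescaling by $d_h$.

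**(E2)** Say that a smooth function $b$ has *order $\nu$* if $b\circ d_r=O(r^\nu)$. Then $r^{-\nu}b\circ d_r$ is smooth up to $r=0$. Hence $|(hX)^Ib|\le C_Ir^\nu$ on $U_r$ whenever $h\le r$.

**(E3)** Let $X$ be horizontal and $\ell=1+\operatorname{ad}_E$. For $k\ge1$, the $Y_j$-coefficient of $\ell^kX$ has order $\nu_j$. The $Y_j$-coefficient of $\ell(\ell-1)X$ has order $\nu_j+1$. For a smooth function $f$, the functions $Ef$ and $E(E-1)f$ have orders $1$ and $2$.

To see (E3), note that $X^r=r\,d_r^*X$ is smooth in $r$ and that $\ell$ corresponds to $r\partial_r$. Thus $(r\partial_r)^kX^r=O(r)$ and $r\partial_r(r\partial_r-1)X^r=O(r^2)$.

### 2.3. Cutoffs

Let $h^{-\gamma}\le L\le h^{-1}$ for some fixed $\gamma>0$. A *cutoff system at scale $L$* is a sequence $\phi_0,\phi_1,\dots$ of bounded self-adjoint tame operators with $\|\phi_1\|\le2$ such that, for all $j$ and $k$,
$$\phi_j(1-\phi_{j+1})\ \text{is negligible},\qquad \operatorname{ad}_{L\phi_j}^kH\ \text{is tame}.\tag{2}$$
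Then $\phi_j(1-\phi_{j'})$ is negligible for all $j'>j$.

For example, take $\psi_j\in C_c^\infty(\{|x|<1\};[0,1])$ with $\psi_0=1$ near $0$ and $\psi_{j+1}=1$ near $\operatorname{supp}\psi_j$. The functions $\phi_j=\psi_j\circ d_{1/r}$ form a cutoff system at scale $L=r/h$, because all $(rX)^I\phi_j$ are bounded. We call them *spatial cutoffs of radius $r$*.

A tempered operator $B$ is *pseudolocal* if, for each $j$ and all large $j'$, both $\phi_jB(1-\phi_{j'})$ and $(1-\phi_{j'})B\phi_j$ are negligible. It is *locally tame* if in addition every $\phi_jB$ is tame. Inserting cutoffs between factors shows that both classes are algebras.

**Lemma 1.** *Let $f\in C_c^\infty(\mathbb R)$ have support in a fixed compact set.*

1. *Every $\operatorname{ad}^k_{L\phi_j}f(H)$ is smoothing.*
2. *The operators $H$ and $f(H)$ are pseudolocal, and any $j'\ge j+2$ works.*
3. *Let $\partial$ be either $\operatorname{ad}_A$ with $A$ tempered, or $\partial_h+h^{-1}\operatorname{ad}_E$. Let $\beta\ge0$. If $h^{\beta l}\partial^lH$ is locally tame for $1\le l\le k$, then $h^{\beta k}\phi_j\partial^kf(H)$ is smoothing. Each of its norms is at most $C\|f\|_{C^N}$ for some $N$.*

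*Proof.* The resolvent $R=(H-w)^{-1}$ has norm at most $|\operatorname{Im}w|^{-1}$ on each $\mathcal H^k$. The Helffer–Sjöstrand formula [Z, Chapter 14] writes $f(H)$ as an integral of $R$ against a compactly supported function that is $O(|\operatorname{Im}w|^\infty)$. So any estimate for $R$ that is polynomial in $|\operatorname{Im}w|^{-1}$ passes to $f(H)$, at the cost of finitely many derivatives of $f$.

Each derivation considered satisfies $\partial R=-R(\partial H)R$. By (2), $\operatorname{ad}^k_{L\phi_j}R$ is therefore tame, with polynomial bounds. For $j'\ge j+2$, modulo negligible operators,
$$\phi_jR(1-\phi_{j'})=L^{-k}\phi_j\,(\operatorname{ad}^k_{L\phi_{j+1}}R)\,(1-\phi_{j'}).$$
The same identity holds for $H$. Since $k$ is arbitrary, this and its adjoint prove part 2. It follows that in part 3 the operators $h^{\beta l}\partial^lR$, and hence $h^{\beta l}\partial^lf(H)$, are locally tame.

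Write $f=ff_1^k$, with $f_1\in C_c^\infty$ equal to $1$ on $\operatorname{supp}f$. In each term of the Leibniz expansion of $h^{\beta k}\partial^kf(H)$, some factor is undifferentiated. The term is thus $B_1g(H)B_2$, with $B_1,B_2$ locally tame and $g\in\{f,f_1\}$. By (I), $\phi_jB_1g(H)B_2$ differs by $O(h^\infty)$ from the smoothing operator $(\phi_jB_1)g(H)(\phi_{j'}B_2)$ when $j'$ is large. This proves part 3. The same factorization proves part 1. ∎

## 3. Waves do not return

The next lemma is a version of the velocity estimates of [HSS]. Its proof uses exponential weights as in [CT].

Fix an even real Schwartz function $\vartheta$ whose Fourier transform equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. Write $\vartheta_T(\tau)=T\vartheta(T\tau)$.

**Lemma 2.** *Let $A,K,W$ be bounded self-adjoint operators and let $\theta\in\mathbb R$. Assume that*
$$W\ge0,\qquad i[K,A]+W\ge\theta,\qquad \|\operatorname{ad}_A^kK\|+\|\operatorname{ad}_A^kW\|\le C_k\quad(k\ge0).$$
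*Let $T\ge1$ and $\|u(0)\|\le C_0$. Suppose $\|(\partial_t+iK)u(t)\|+\|Wu(t)\|\le\kappa$ on $[0,T]$. Then for $t\in[0,T]$ and real $a,b$,*
$$\|1_{A\le b}u(t)\|\le\|1_{A<a}u(0)\|+T\kappa+Ce^{-(a+\theta t-b)/\sqrt T}+C'_NT^{-N}.$$
*The constants depend only on the $C_k$ and $N$.*

*Proof.* Put $\beta=T^{-1/2}$ and $G=-iK-\beta W$. The semigroup $e^{tG}$ is contractive, so Duhamel's formula gives $\|u(t)-e^{tG}u(0)\|\le T\kappa$. It remains to bound $1_{A\le b}e^{tG}1_{A\ge a}$.

Let $G(w)=e^{iwA}Ge^{-iwA}$ and $\tilde G=\vartheta_{1/\beta}*G(\cdot)$. The function $\tilde G$ is entire, and $\tilde G''$ is uniformly bounded on $|\operatorname{Im}w|\le\beta$. All higher moments of $\vartheta$ vanish, so $\tilde G(0)=G+O(\beta^\infty)$ and $\tilde G'(0)=i[A,G]+O(\beta^\infty)$. Taylor's formula gives
$$\operatorname{Re}\tilde G(i\beta)=-\beta\,(W+i[K,A])+O(\beta^2)\le-\beta\theta+C\beta^2.$$
By analytic continuation, $\tilde G(i\beta)=e^{-\beta A}\tilde G(0)e^{\beta A}$. Therefore
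$$\|1_{A\le b}e^{t\tilde G(0)}1_{A\ge a}\|\le e^{\beta(b-a)-\beta\theta t+C\beta^2t}.$$
Finally $\beta^2t\le1$, and $e^{t\tilde G(0)}-e^{tG}=O(T^{-\infty})$. ∎

Fix $\chi,\chi_1\in C_c^\infty((0,\infty);[0,1])$ with $\chi=1$ near $[2^{-m},1]$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Let $\tau_0=\min\operatorname{supp}\chi_1$.

**Proposition 3.** *Fix a cutoff system at scale $L$. Let $A$ be symmetric and pseudolocal, and let $v,v'$ be tame vectors. Assume, for all $j$ and $k$:*

- **(A1)** *$\phi_j\operatorname{ad}_A^kH$ and $\operatorname{ad}_A^k\phi_j$ are tame;*
- **(A2)** *$\|\phi_3(i[H,A]-mH)\chi_1(H)\|\le m\tau_0/16$;*
- **(A3)** *$(1-\phi_0)v$ is negligible, and $\phi_jA^kv$ and $\phi_jA^kv'$ are tame.*

*Then there is $c_0\in(0,1]$ such that, for small $h$ and every $N$,*
$$|\langle e^{-itH}\chi(H)v,\chi(H)v'\rangle|\le C_N(1+|t|)^{-N}\qquad\text{for }|t|\le c_0L.$$

*Proof.* Let $\Theta=1_{[0,1/h]}(H)$. Since $1-\Theta$ is negligible, we may replace $A$ by the bounded operator $\Theta A\Theta$. This changes (A2) by $O(h^\infty)$ and preserves the other hypotheses.

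Let $K=g(H)$, where $g\in C_c^\infty$ is real and $g(\tau)=\tau$ on $\operatorname{supp}\chi_1$. Put $u=\chi(H)v$, $u'=\chi(H)v'$ and $u(t)=e^{-itH}u=e^{-itK}u$. We treat $t\ge0$. Negative times follow by changing signs.

*Step 1: confinement.* Let $V=L\phi_0$. By (A3), every $(V-L)^kv$ is tame. Lemma 1(1) then gives $\|(V-L)^ku\|\le C_k$, so $\|1_{V<L/2}u\|=O(h^\infty)$.

Apply Lemma 2 with $V$ in place of $A$, and with $W=0$, $\theta=-\|[K,V]\|$, $T=L$, $a=L/2$, $b=L/4$. For small $c_0$ and $t\le c_0L$ we obtain $\|1_{V\le L/4}u(t)\|=O(h^\infty)$. Thus, up to $O(h^\infty)$, $u(t)$ is $\phi_0$ applied to a bounded vector. By (2) and (I),
$$(1-\phi_1)u(t)=O(h^\infty)\quad\text{in every }\mathcal H^k.\tag{3}$$

*Step 2: a positive commutator.* Put $\Pi=\chi_1(H)\phi_1$ and $\tilde K=\phi_3K\phi_3$. Since $A$ is pseudolocal, multiplying $\operatorname{ad}_A^k\phi_j$ on either side by $\phi_{j'}$, with $j'$ large, changes it by a negligible operator. So (A1), Lemma 1(3) and (I) show that all $\operatorname{ad}_A^k\Pi$ and $\operatorname{ad}_A^k\tilde K$ are smoothing.

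By Lemma 1(2), $\phi_3\Pi=\Pi$ and $\tilde K\Pi=H\Pi$, up to $O(h^\infty)$ in all norms. Let $B=i[\tilde K,A]$ and $\theta=m\tau_0/4$. For small $h$, (A2) gives
$$\Pi^*B\Pi=\Pi^*i[H,A]\Pi+O(h^\infty)\ge4\theta\,\Pi^*\Pi-2\theta .$$
For a unit vector $f$ put $\alpha=\|(1-\Pi)f\|$. Then
$$\langle Bf,f\rangle\ge2\theta-C\alpha\ge\theta-C'\alpha^2 .$$
Hence $B+W\ge\theta$ for $W=C'(1-\Pi)^*(1-\Pi)$. By (3), $\Pi u(t)=u(t)+O(h^\infty)$. So $Wu(t)$ and $(\partial_t+i\tilde K)u(t)$ are $O(h^\infty)$.

*Step 3: escape.* We have
$$A^k\phi_1u'=\sum_l\binom kl\operatorname{ad}_A^l\big(\phi_1\chi(H)\big)A^{k-l}v' .$$
The commutators here are smoothing, and they absorb a cutoff $\phi_j$ on the right up to $O(h^\infty)$ when $j$ is large. By (A3), $\|A^k\phi_1u'\|\le C_k$. The same argument and (3) give $\|A^ku\|\le C_k$.

For $1\le t\le c_0L$, apply Lemma 2 to $A,\tilde K,W$ with $T=t$ and $b=-a=\theta t/4$. Since $t\le h^{-1}$, it gives $\|1_{A\le\theta t/4}u(t)\|=O(t^{-\infty})$. Also $\|1_{A>\theta t/4}\phi_1u'\|=O(t^{-\infty})$. By (3), $\langle u(t),u'\rangle=\langle u(t),\phi_1u'\rangle+O(h^\infty)$, and the result follows. ∎

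## 4. From non-return to eigenvalue counting

**Lemma 4.** *There are bounded functions $c,c'$ on $M$ with the following property. For smooth $f$ supported in a fixed compact subset of $(0,\infty)$, and some $N_0$,*
$$h^Q\operatorname{tr}f(H)(y,y)=c(y)\int f\,d(\tau^{Q/m})+h\,c'(y)\int f\,d(\tau^{(Q-1)/m})+O(h^{3/2}\|f\|_{C^{N_0}}).$$

*Proof.* Call the left side $F(h,f)$, and let $\partial=\partial_h+h^{-1}\operatorname{ad}_E$. We have $E(y)=0$ and $\operatorname{div}E(y)=Q$. Hence $[E,B](y,y)=QB(y,y)$ for every operator $B$ with smooth kernel, and so
$$\partial_h^2F=h^Q\operatorname{tr}\,(\partial^2f(H))(y,y).$$

Use spatial cutoffs at scale $L=h^{-1/(4s)}$. We have $\partial(hX)=\ell X$ and $\partial^2(hX)=h^{-1}\ell(\ell-1)X$. Expand these in the tame frame $h^{\nu_j}Y_j$. By (E2) and (E3), on $U_{hL}$ the coefficients and their $hX$-derivatives are $O(L^s)$ and $O(L^{s+1})$ respectively. In the same sense $\partial P_I=O(L)$ and $\partial^2P_I=O(L^2)$. So $h^{1/4}\partial H$ and $h^{1/2}\partial^2H$ are locally tame.

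Lemma 1(3) and (E1) give $|\partial_h^2F|\le Ch^{-1/2}\|f\|_{C^{N_0}}$. Integrating twice,
$$F(h,f)=F_0(f)+hF_1(f)+O(h^{3/2}\|f\|_{C^{N_0}}),$$
where $F_0,F_1$ are distributions on $(0,\infty)$, bounded uniformly in $y$. The identity $F(rh,f(r^{-m}\cdot))=r^QF(h,f)$ shows that they are homogeneous, of the stated degrees. ∎

Let $T_0=h^{-\gamma}$, where $\gamma>0$ is fixed and small. Let $\Delta(y,h)$ be the error on one dyadic interval:
$$\Delta(y,h)=\big|h^Q\big(e(y,h^{-1})-e(y,(2h)^{-1})\big)-c(y)(1-2^{-Q})\big| .$$

**Lemma 5.** *For each $\mathbf e$ in an orthonormal basis of $\mathcal E_y$, write $\chi(H)h^{Q/2}\delta_y\mathbf e=\sum_ku_k$, with at most $h^{-1}$ terms. Choose times $T_k\in[T_0,h^{-1}]$. Assume that, whenever $\max(T_k,T_l)>T_0$,*
$$\langle e^{-itH}u_k,u_l\rangle=O(h^\infty)\quad\text{for } T_0/2\le|t|\le\max(T_k,T_l).$$
*Then*
$$\Delta(y,h)\le Ch+C\sum_{\mathbf e}\Big(\sum_k\sqrt{w_k}\Big)^2,\qquad w_k=\frac1{T_k}\int_{|t|\le T_k}|\langle e^{-itH}u_k,u_k\rangle|\,dt .$$

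*Proof.* Let $\mu_{kl}(I)=\langle1_I(H)u_k,u_l\rangle$ and $J=(2^{-m},1]$. Testing the positive measure $\mu_{kk}$ against a Fejér kernel gives $\mu_{kk}(I)\le Cw_k$ for intervals with $|I|\le1/T_k$.

Put $T=\max(T_k,T_l)$. By Cauchy–Schwarz, $|\mu_{kl}|(I)\le C\sqrt{w_kw_l}$ when $|I|\le1/T$. Moreover
$$|1_J-1_J*\vartheta_T|(\tau)\le C(1+T\operatorname{dist}(\tau,\partial J))^{-2}.$$
Therefore
$$\mu_{kl}(J)=\int(1_J*\vartheta_T)\,d\mu_{kl}+O(\sqrt{w_kw_l}).$$
The Fourier transform of $\vartheta_T-\vartheta_{T_0}$ is supported in $T_0/2\le|t|\le T$. So we may replace $\vartheta_T$ by $\vartheta_{T_0}$, with error $O(h^\infty)$.

Now sum over $k$, $l$ and $\mathbf e$. The main term is $h^Q\operatorname{tr}f(H)(y,y)$ with $f=\chi^2\,(1_J*\vartheta_{T_0})$. For small $\gamma$ we have $h^{3/2}\|f\|_{C^{N_0}}\le Ch$. Convolution with $\vartheta_{T_0}$ changes a fixed test function by $O(T_0^{-\infty})$. So by Lemma 4 the main term is $c(y)(1-2^{-Q})+O(h)$. ∎

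Suppose $\Delta=O(h^\theta)$ with $0<\theta\le1$, in $L^\infty(M)$ or in $L^1(M)$. Summing over $h=2^j/\lambda$ and using $Q\ge2$ gives $e(\cdot,\lambda)-c\lambda^Q=O(\lambda^{Q-\theta})$ in the same norm. It remains to estimate $\Delta$.

## 5. Proof of (a) and (b)

Let $\eta>0$ be small. Use spatial cutoffs of radius
$$r=\eta h^{1-1/s}\ \text{ in case (a)},\qquad r=\eta\ \text{ in case (b)}.$$
Take $A=-i(E+\frac12\operatorname{div}E)$ and $v=v'=h^{Q/2}\delta_y\mathbf e$.

In case (b), choose the frames $Y_j$ to be homogeneous left-invariant frames of the local Carnot models. Then the flow of $E$ preserves $\mathcal D$ in a fixed neighbourhood of $y$.

By (E3), for horizontal $X$ and $k\ge1$,
$$\operatorname{ad}_E^k(hX)=(-1)^khX+\sum_j(h^{1-\nu_j}b_j)\,h^{\nu_j}Y_j,\tag{4}$$
where $b_j$ has order $\nu_j$. In case (b), only terms with $\nu_j=1$ occur near $y$. By (E2), on $U_r$ the coefficient $h^{1-\nu_j}b_j$ and its $hX$-derivatives are $O(hL^{\nu_j})$, where $L=r/h$. In both cases this is $O(\eta)$, with constants independent of $\eta$.

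The functions $E^k\phi_j$ are again fixed test functions composed with $d_{1/r}$. The term $\operatorname{div}E$ contributes only $h$ times smooth functions to commutators with $hX$. So (A1) holds.

On $U_r$ we also have $EP_I=O(\eta)$. By (4) with $k=1$ and the Leibniz rule, $i[H,A]-mH$ is a finite sum of terms $bB$. Here $B$ is tame and independent of $\eta$, and $|b|\le C(\eta+h)$ on $U_r$. This gives (A2) for small $\eta$.

Since $E(y)=0$, the vector $Av$ is a constant multiple of $v$. Also $\phi_0v=v$. So (A3) holds.

Proposition 3 now lets us apply Lemma 5 with a single term and $T_1=c_0L$, and it gives $w_1\le C/L$. Thus $\Delta=O(h^{1/s})$ in case (a), and $\Delta=O(h)$ in case (b). ∎

## 6. Proof of (c)

Let $s=2$, $n_1=\operatorname{rank}\mathcal D$ and $n_2=n-n_1$. Cover $M$ by finitely many relatively compact subsets of charts $(x,z)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$ in which $\mathcal D$ is spanned by
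$$X_i=\partial_{x_i}+\Gamma_i(x,z)\cdot\partial_z .$$
Conjugating by the square root of the density, we may use Lebesgue measure in each chart.

Let $\zeta$ be dual to $z$. On the space of $(x,z,\zeta)$ define
$$q_i=\zeta\cdot\Gamma_i,\qquad \alpha=\zeta\cdot dz-\sum q_i\,dx_i,\qquad\Omega=d\alpha,$$
$$\mathcal X_i=X_i-\partial_zq_i\cdot\partial_\zeta,\qquad \omega_{ij}=\zeta\cdot(X_i\Gamma_j-X_j\Gamma_i).$$
The matrix $\omega$ is the Levi form. Direct calculation gives
$$\alpha(\mathcal X_i)=0,\qquad \iota_{\mathcal X_i}\Omega=-\sum_j\omega_{ij}\,dx_j.\tag{5}$$
For an index set $I$ of even size, let $\operatorname{Pf}_I$ be the Pfaffian of $(\omega_{ij})_{i,j\in I}$, with $\operatorname{Pf}_\emptyset=1$. Homogeneity always refers to the variable $\zeta$.

### 6.1. A uniform generator of dilations

The constants in the next lemma do not depend on how small the nonzero eigenvalues of $\omega$ are. Its proof is a quantitative form of the splitting argument of Darboux and Weinstein [W].

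**Lemma 6.** *Let $\mathbb B$ be the complex ball of radius $R\le\frac12$ about $o=(0,0,\sigma)$, where $\sigma$ is a real unit vector. Let the $\Gamma_i$ be holomorphic on $\mathbb B$, real at real points, and bounded by $C_0$ together with their first derivatives. Assume $\Gamma_i(0,0)=0$ and*
$$|\operatorname{Pf}_I-\operatorname{Pf}_I(o)|\le\tfrac12|\operatorname{Pf}_I(o)|\quad\text{on }\mathbb B,\text{ for all }I.\tag{6}$$
*Then on the ball of radius $cR$ there are holomorphic functions $a$ and $g_1,\dots,g_{n_1}$, real at real points, with $a$ homogeneous of degree $1$ and the $g_j$ of degree $0$, such that:*

1. *$\mathcal X_ia+\sum_j\omega_{ij}g_j=0$;*
2. *$\mathcal X_ig_j=\delta_{ij}$ on $\{x=z=0\}$;*
3. *$a-2z\cdot\zeta$ and $g_j$ vanish on $\{x=0\}$;*
4. *$|a-2z\cdot\zeta|\le C|(x,z)|^2$ and $|g_j|\le C|(x,z)|$.*

*The constants $c,C$ depend only on $C_0$ and $n$.*

*Proof.* **Coordinates.** We first construct holomorphic coordinates $(\tilde x,\tilde z,\tilde\zeta)$ on a ball of radius $cR$. Each coordinate will be homogeneous and real at real points. The Jacobian matrix and its inverse will be bounded. We will have $\{\tilde x=0\}=\{x=0\}$, with $(\tilde z,\tilde\zeta)=(z,\zeta)$ on this set, and
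$$\Omega=d\tilde\zeta\wedge d\tilde z+\sum\kappa_{ij}\,d\tilde x_i\wedge d\tilde x_j\tag{7}$$
with constants $\kappa_{ij}$.

We use induction on $n_1$, the case $n_1=0$ being trivial. Bounded commuting holomorphic vector fields that are uniformly transverse to a coordinate subspace have flow-box coordinates on a ball of radius $cR$, with bounded Jacobian and inverse. This follows by rescaling to $R=1$ and using Cauchy's estimates. By (6), the rank of $\omega$ is constant on $\mathbb B$.

*Suppose $\omega$ is singular.* Among the sets $I$ of size $\operatorname{rank}\omega$, choose one maximizing $|\operatorname{Pf}_I(o)|$. Renumber so that $1\notin I$. The kernel of $\omega$ contains a vector $k$ with
$$k_1=1,\qquad k_j=\pm\operatorname{Pf}_{(I\cup\{1\})\setminus\{j\}}/\operatorname{Pf}_I\quad(j\in I),$$
and all other entries zero. By (6) these entries are bounded.

The field $U=\sum k_j\mathcal X_j$ is therefore bounded. It satisfies $Ux_1=1$ and, by (5), $\iota_U\Omega=0$. Let $\pi$ be the projection along $U$ onto $\Sigma=\{x_1=0\}$. Then $\Omega=\pi^*(\Omega|_\Sigma)$. Put $\tilde x_1=x_1$.

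*Suppose $\omega$ is invertible.* Its inverse $(\omega^{ij})$ has entries that are ratios of Pfaffians, up to sign. Renumber so that $|\omega^{12}(o)|$ is maximal, and put $\kappa=1/\omega^{12}(o)$. Since $\omega$ is bounded, so is $\kappa$. By (6), all $\kappa\omega^{ij}$ are bounded and $|\kappa\omega^{12}|\ge\frac13$.

Define $\Xi_f$ by $\iota_{\Xi_f}\Omega=-df$. By (5), the span of the $\mathcal X_i$ is $\Omega$-orthogonal to $\ker dx$. On these two spaces $\Omega$ equals $-\omega$ and $d\zeta\wedge dz$ respectively. Hence $|\kappa\Xi_f|\le C|df|$ for every $f$. Also $\Xi_{x_1}=\sum_j\omega^{1j}\mathcal X_j$.

So $U_2=\kappa\Xi_{x_1}$ is bounded and uniformly transverse to $\{x_2=0\}$. Put $\tilde x_1=x_1$, and solve $U_2\tilde x_2=1$ with $\tilde x_2=0$ on $\{x_2=0\}$. The function $\tilde x_2$ has bounded differential and is homogeneous of degree $1$.

The field $U_1=-\kappa\Xi_{\tilde x_2}$ is bounded, and $U_i\tilde x_j=\delta_{ij}$ for $i,j\le2$. The Poisson bracket of $\tilde x_1$ and $\tilde x_2$ is constant, so $U_1$ and $U_2$ commute. Let $\pi$ be the projection along them onto $\Sigma=\{x_1=x_2=0\}$. The closed form $\Omega-\kappa\,d\tilde x_1\wedge d\tilde x_2$ is annihilated by $U_1$ and $U_2$, so it equals $\pi^*(\Omega|_\Sigma)$.

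In both cases $\pi$ commutes with dilation in $\zeta$. The form $\alpha|_\Sigma$ has the same shape as $\alpha$, with fewer $x$-variables. Its Levi form is a principal submatrix of $\omega$, so it satisfies (6). Pulling back by $\pi$ the coordinates given by induction completes the construction.

**The generator.** Let $\mathcal V=\tilde x\cdot\partial_{\tilde x}+2\tilde z\cdot\partial_{\tilde z}$. Then $|\mathcal V|\le C|(x,z)|$, and $\mathcal V=2z\cdot\partial_z$ on $\{x=0\}$. Set
$$a=\alpha(\mathcal V),\qquad g_j=\mathcal Vx_j .$$
Part 3 and the bound on $g_j$ follow at once.

By (7), $\mathcal L_{\mathcal V}\Omega=2\Omega$. The new coordinates are homogeneous, so $\mathcal V$ commutes with $Z=\zeta\cdot\partial_\zeta$. This gives the stated homogeneity. Since $\alpha=\iota_Z\Omega$, it also gives $\mathcal L_{\mathcal V}\alpha=2\alpha$, that is,
$$da=2\alpha-\iota_{\mathcal V}\Omega .$$
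Evaluating on $\mathcal X_i$ and using (5) proves part 1. Moreover
$$d(a-2z\cdot\zeta)=-2\sum q_i\,dx_i-2z\cdot d\zeta-\iota_{\mathcal V}\Omega=O(|(x,z)|),$$
which completes part 4.

Finally write $x_j=\sum_lf_{jl}\tilde x_l$. Then $g_j-x_j=\sum_l(\mathcal Vf_{jl})\tilde x_l$ vanishes to second order on $\{x=z=0\}$. This proves part 2. ∎

### 6.2. The scale function

Fix a small $\epsilon>0$. Constants may now depend on $\epsilon$. Take $\gamma\le\epsilon$ in the definition of $T_0$. Cover the chart domains by grids of cubes of side $h^\epsilon$. We will bound the average of $\Delta(y,h)$ over each such cube $\mathsf C$.

Let $\Gamma_i^\circ$ be the Taylor polynomial of $\Gamma_i$ of degree $\lceil2/\epsilon\rceil$ at the centre of $\mathsf C$. From now on $q_i$, $\mathcal X_i$ and $\omega$ are formed from $\Gamma^\circ$.

Let $F$ be the product of those $\operatorname{Pf}_I$ that are not identically zero. It is a polynomial of bounded degree, homogeneous in $\zeta$. Let $\mathcal Z$ be its complex zero set. For $y\in\mathsf C$ and $\sigma\in S^{n_2-1}$ put
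$$\rho(y,\sigma)=c_1\min\{h^\epsilon,\operatorname{dist}((y,\sigma),\mathcal Z)\},$$
where $c_1\le\frac1{10}$ is a small constant. Thus $\rho$ is $\frac1{10}$-Lipschitz.

Suppose $\rho(y,\sigma)>0$. Factoring each Pfaffian along complex lines through $(y,\sigma)$ shows that (6) holds on a ball whose radius is a fixed fraction of the distance to $\mathcal Z$.

Now translate $y$ to $0$, replace $z$ by $z-\sum x_i\Gamma_i^\circ(y)$, and rotate $z$ so that $\sigma=(1,0,\dots,0)$. These changes distort distances by a bounded factor and make $\Gamma_i^\circ(0)=0$. We call the result *normalized coordinates*. For $c_1$ small, Lemma 6 then provides $a$ and $g_j$ on the ball of radius $10\rho(y,\sigma)$.

**Lemma 7.** *The set $\{(y,\sigma)\in\mathsf C\times S^{n_2-1}:\rho(y,\sigma)\le r\}$ has measure at most $Crh^{-\epsilon}|\mathsf C|$.*

*Proof.* The claim is trivial if $r\ge c_1h^\epsilon$. By homogeneity, it suffices to show that the points of the real box $\mathsf C\times[-2,2]^{n_2}$ within distance $r$ of $\mathcal Z$ have measure at most $Crh^{-\epsilon}|\mathsf C|$.

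Fix a finite set of real unit vectors $\xi$ such that $\max_\xi|G(\xi)|$ is a norm on homogeneous polynomials $G$ of each degree up to the bound on $\deg F$. Let $p$ be within $r$ of $\mathcal Z$, with $F(p)\ne0$. Write $F(p+w)=\sum_k F_k(w)$ with $F_k$ homogeneous of degree $k$ in $w$.

This sum vanishes for some $|w|\le r$. Hence $|F_k(\xi)|r^k\ge c|F(p)|$ for some $k\ge1$ and some $\xi$. So the polynomial $t\mapsto F(p+t\xi)$ has a complex root of modulus at most $Cr$.

On each real line parallel to $\xi$, such points $p$ have total length at most $Cr$. The projection of the box along $\xi$ has area at most $Ch^{-\epsilon}|\mathsf C|$. Fubini's theorem finishes the proof. ∎

### 6.3. Decomposition of the point mass

Fix $y\in\mathsf C$ and $\mathbf e$. For a bounded function $b(\zeta)$ put $v[b]=h^{Q/2}\beta\,b(D_z)\delta_y\mathbf e$. Here $\beta$ is a fixed cutoff in the chart, equal to $1$ near all the cubes. For every $N$ there is $N'$ such that
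$$\|v[b]\|^2_{\mathcal H^{-N'}}\le C_Nh^{2n_2}\int|b(\zeta)|^2(1+h^2|\zeta|)^{-N}d\zeta .\tag{8}$$

To prove this, apply $|f(0)|^2\le Ch^{-1}\int_0^h(|f|^2+|hf'|^2)$ successively along the flows of the $X_i$. This bounds the $L^2$ norm of $\beta f$ on the slice $\{x=\text{const}\}$ through $y$ by $Ch^{-n_1/2}\sum_{|I|\le n_1}\|(hX)^If\|$. Then use the tameness of $h^2\partial_z$, Plancherel's theorem in $z$, and duality.

Take a dyadic partition of unity in $|\zeta|$, with shells $\Lambda/2\le|\zeta|\le2\Lambda$ for
$$h^{-1-4\epsilon}\le\Lambda\le h^{-2-\epsilon},$$
together with one low-frequency and one high-frequency piece. Put
$$\rho_\Lambda=h^{-1-3\epsilon}/\Lambda,\qquad\tilde\rho(\sigma)=\max\{\rho(y,\sigma),\rho_\Lambda\}.$$

Since $\tilde\rho$ is Lipschitz, the sphere has a Whitney partition of unity [H2, §1.4]. Its elements are supported in caps of bounded overlap, with centres $\sigma$ and radii $\tilde\rho(\sigma)/10$. Their derivatives of order $k$ are $O(\tilde\rho^{-k})$. Use it to split the shell at $\Lambda$ into conic pieces. Call a piece *good* if its centre satisfies $\rho(y,\sigma)>\rho_\Lambda$.

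**Proposition 8.** *Let $b$ be a good piece with centre $\sigma$, and write $\rho=\rho(y,\sigma)$. Let $b'$ be any sum of distinct pieces. Then*
$$\langle e^{-itH}\chi(H)v[b],\chi(H)v[b']\rangle=O(h^\infty)\qquad\text{for }T_0/2\le|t|\le c_0\rho/h .$$

*Proof.* We verify the hypotheses of Proposition 3 with $L=\rho/h$. Put $\hbar=(\rho^2\Lambda)^{-1}$. Because the piece is good,
$$\rho,\qquad h/\rho,\qquad(h\rho\Lambda)^{-1},\qquad\hbar\qquad\text{are all }O(h^\epsilon).\tag{9}$$

*The calculus.* Use normalized coordinates and write $\zeta=(\zeta_1,\zeta')$. The box
$$\mathcal B=\{|(x,z)|<\rho,\ \ |\zeta'|<\rho\zeta_1,\ \ \Lambda/8<\zeta_1<8\Lambda\}$$
is a fixed open set in the rescaled variables $(x/\rho,\,z/\rho,\,\zeta_1/\Lambda,\,\zeta'/(\rho\Lambda))$. Let $S$ be the class of matrix symbols on a slightly larger box that are bounded, with all derivatives, in these variables.

For $f\in S$, cut $f$ off outside $\mathcal B$, take its Weyl quantization in $z$ with $x$ as a parameter, and multiply by $\beta$ on both sides. Call the result $\operatorname{Op}f$, and let $\mathcal S=\operatorname{Op}S$.

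In the rescaled variables this is the standard semiclassical calculus [Z, Chapters 4 and 13], with Planck constant at most $\hbar$ in each variable. Thus
$$\operatorname{Op}f\operatorname{Op}f'\in\operatorname{Op}(ff')+\hbar\mathcal S,\qquad\|\operatorname{Op}f\|\le\sup|f|+o(1).$$
For scalar $f$ we also have
$$i[\operatorname{Op}f,\operatorname{Op}f']\in\operatorname{Op}\{f,f'\}+\hbar^2\mathcal S,\qquad\{f,f'\}\in\hbar S.$$

Here and below, operator identities are microlocal on $\mathcal B$. They hold, modulo residual terms, after composition with any element of $\mathcal S$ supported in a fixed compact subset of $\mathcal B$. Residual terms are differential operators in $x$ whose coefficients have smooth $O(h^\infty)$ kernels in $z$. They are negligible.

We have $q_i\in\rho\Lambda S$ and $\omega_{ij}\in\Lambda S$. Extend $a$ and $g_j$ by homogeneity. Lemma 6 and Cauchy's estimates give
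$$a-2z\cdot\zeta\in\rho^2\Lambda S,\qquad g_j\in\rho S.$$

Let $p_i=D_{x_i}+q_i^w$ be the symmetric differential operator with Weyl symbol $\xi_i+q_i$. Then $[p_i,\mathcal S]\subset\rho^{-1}\mathcal S$ and $i[p_i,p_j]=\operatorname{Op}\omega_{ij}$. By Taylor's theorem $\Gamma_i-\Gamma_i^\circ\in h^2S$, so $hX_i\in ihp_i+o(1)\mathcal S$. Thus $\mathcal S$ is stable under adjoints and under commutation with $hX_i$, and its elements are tame.

Let $\mathcal A$ be the algebra generated by $\mathcal S$ and the $hp_i$. Its elements are tame after localization in $\mathcal B$. Since $P_I-P_I(y)\in\rho S$,
$$H\in\sum_{|I|=m}P_I(y)(ihp)^I+o(1)\mathcal A.\tag{10}$$

*The cutoffs.* Let $\phi_j=\operatorname{Op}\psi_j$, where the $\psi_j$ are fixed nested scalar cutoffs in the rescaled variables, with values in $[0,1]$. We take them supported in $\mathcal B\cap\{|(x,z)|<\eta\rho\}$, with $\psi_0=1$ on a fixed neighbourhood of $\{x=z=0\}\times\operatorname{supp}b$.

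Then $[L\phi_j,hp_i]\in\mathcal S$ and $[L\phi_j,\mathcal S]\subset(h\rho\Lambda)^{-1}\mathcal S$. By (9), the $\phi_j$ form a cutoff system at scale $L$. By the choice of $\psi_0$, the vector $(1-\phi_0)v[b]$ is negligible.

*The generator.* Let $A$ be the symmetric part of $\operatorname{Op}a+\sum_j(\operatorname{Op}g_j)p_j$. It is pseudolocal, and microlocally on $\mathcal B$,
$$A=2z\cdot D_z+\hbar^{-1}B_0+\sum_j(\operatorname{Op}g_j)p_j+B_1.\tag{11}$$
Here $B_0=\hbar\operatorname{Op}(a-2z\cdot\zeta)$ and $B_1$ are scalar elements of $\mathcal S$.

Commutation with $z\cdot D_z$ preserves $\mathcal S$ and is given exactly by the Poisson bracket. So (11) yields
$$[A,\mathcal S]\subset\mathcal S+(h\rho\Lambda)^{-1}\sum_j\mathcal S\,hp_j\subset\mathcal A .$$
The calculus also gives
$$\begin{aligned}
i[p_i,\operatorname{Op}a]&\in\operatorname{Op}(\mathcal X_ia)+\rho^{-1}\mathcal S,\\
i[p_i,\operatorname{Op}g_j]&\in\operatorname{Op}(\mathcal X_ig_j)+\hbar\mathcal S,\\
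(\operatorname{Op}g_j)\,i[p_i,p_j]&\in\operatorname{Op}(\omega_{ij}g_j)+\rho^{-1}\mathcal S .
\end{aligned}$$
The large terms $\mathcal X_ia$ and $\sum_j\omega_{ij}g_j$ cancel by Lemma 6(1). Using (9), we obtain
$$i[hp_i,A]\in hp_i+\sum_j\operatorname{Op}(\mathcal X_ig_j-\delta_{ij})\,hp_j+o(1)\mathcal A.\tag{12}$$
Thus $\operatorname{ad}_A$ preserves $\mathcal A$, which proves (A1).

By (10) and (12), $i[H,A]-mH$ is, modulo $o(1)\mathcal A$, a finite sum of terms $\operatorname{Op}(\mathcal X_ig_j-\delta_{ij})B$ with $B\in\mathcal A$ independent of $\eta$. The symbol $\mathcal X_ig_j-\delta_{ij}$ lies in $S$ and vanishes on $\{x=z=0\}$. So it is $O(\eta)$ on $\operatorname{supp}\psi_3$. The norm in (A2) is therefore at most $C\eta+o(1)$, and (A2) holds for small $\eta$.

By Lemma 6(3), $B_0\delta_y=0$ and $(\operatorname{Op}g_j)\delta_y=0$. Hence
$$(\operatorname{Op}g_j)p_j\delta_y=[\operatorname{Op}g_j,p_j]\delta_y\in\mathcal S\delta_y .$$
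By (11), $A\delta_y\in\mathcal S\delta_y$. Since $\operatorname{ad}_A$ preserves $\mathcal A$, the operator $A$ preserves $\mathcal A\delta_y$, microlocally on $\mathcal B$.

The pieces meeting the enlarged box have comparable values of $\Lambda$ and $\tilde\rho$. So $b$ and $b'$ restrict to elements of $S$. With (E1), this shows that $\phi_jA^kv[b]$ and $\phi_jA^kv[b']$ are tame. The vectors $v[b]$ and $v[b']$ are tame by (8). This proves (A3), and Proposition 3 applies. ∎

### 6.4. Summation

Group the good pieces according to $\Lambda$ and the dyadic number $r$ with $r\le\rho(y,\sigma)<2r$. There are $O(|\log h|^2)$ groups. For the $k$-th group let $b_k$ be the sum of its pieces, and set
$$u_k=\chi(H)v[b_k],\qquad T_k=c_0r/h\ge T_0 .$$
Put all remaining pieces into one term $u_0$, with time $T_0$.

The number of pieces is bounded by a power of $h^{-1}$. So Proposition 8 gives the hypothesis of Lemma 5: for each pair of groups, apply it to the pieces of the group with the larger time.

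Write $\operatorname{av}$ for the average over $y\in\mathsf C$. On $\operatorname{supp}b_k$ we have $\rho(y,\zeta/|\zeta|)\le4r$. By (8) and Lemma 7, $\operatorname{av}\|u_k\|^2\le Crh^{-\epsilon}$. Hence for $k\ge1$,
$$\operatorname{av}w_k\le C\frac{T_0}{T_k}\operatorname{av}\|u_k\|^2+O(h^\infty)\le Ch^{1-2\epsilon}.$$

For $u_0$ we use $w_0\le2\|u_0\|^2$ and (8). The high-frequency piece contributes $O(h^\infty)$, and the low-frequency piece contributes $O(h^{1-4\epsilon})$. The remaining pieces in the shell at $\Lambda$ are supported where $\rho(y,\zeta/|\zeta|)\le2\rho_\Lambda$. By Lemma 7 they contribute, on average, at most
$$C\,h^2\Lambda\cdot\rho_\Lambda h^{-\epsilon}=Ch^{1-4\epsilon}.$$

Lemma 5 and the Cauchy–Schwarz inequality give $\operatorname{av}\Delta\le Ch^{1-4\epsilon}|\log h|^4$. Summing over the cubes, $\|\Delta(\cdot,h)\|_{L^1(M)}=O(h^{1-5\epsilon})$. Since $\epsilon$ is arbitrary, (c) follows. ∎

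## 7. Proof of (d)

We may assume $\gamma<1$. Let $M'$ be a compact quotient of a Carnot group of step $s$, with homogeneous dimension $Q'$ and nonnegative sub-Laplacian $P'$. On $M=S^1\times M'$ take the product distribution, which is flat, and for even $m$ put
$$P=D_t^m+(P')^{m/2}.$$
The operators $D_t$ and $P'$ commute, so $P^k$ has the same domain as $(D_t^2+P')^{mk/2}$. Thus (1) holds, and $Q=Q'+1$.

For a large integer $k$, combine $e^{ikt}$ with the eigenfunctions of $(P')^{m/2}$ whose eigenvalues lie in $(0,k^{m-1-\gamma}]$. By Weyl's law on $M'$,
$$N(k+k^{-\gamma})-N(k)\ge c\,k^{Q'-Q'(1+\gamma)/m}.$$
A remainder $O(\lambda^{Q-1-\gamma})$ would bound the left side by $Ck^{Q'-\gamma}$. This is impossible once $m>Q'(1+\gamma)/\gamma$. ∎
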